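# A counterexample to Erdős's conjecture on graphs of girth five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured that an $n$-vertex graph with no triangle and no four-cycle has at most $(1+o(1))(n/2)^{3/2}$ edges, so that the incidence graphs of projective planes are asymptotically extremal. We disprove this conjecture. For infinitely many $n$ we construct such a graph with more than $1.0085\,(n/2)^{3/2}$ edges, and we show that the conjecture fails even for 3-colourable graphs. The method also improves, for all large $n$, the constant $1/(3\sqrt3)$ in the lower bound for 3-uniform hypergraphs with no Berge four-cycle.

## 1. Introduction

### 1.1 Previous results

Let $\operatorname{ex}(n,\{C_3,C_4\})$ be the maximum number of edges in an $n$-vertex graph with no cycle of length three or four. Let $z(n)$ be the maximum number of edges in an $n$-vertex bipartite graph with no four-cycle. The classical bounds are

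$$(1+o(1))\Big(\frac n2\Big)^{3/2}=z(n)\le \operatorname{ex}(n,\{C_3,C_4\})\le\Big(\frac12+o(1)\Big)n^{3/2};$$

see [13] for their history. The following conjecture of Erdős [4] was restated by Erdős and Simonovits [5].

**Conjecture (Erdős, 1975).** $\operatorname{ex}(n,\{C_3,C_4\})=(1+o(1))\,z(n)$.

The corresponding statement is true when the triangle is replaced by any longer odd cycle. Erdős and Simonovits [5] proved this for $C_5$, and Keevash, Sudakov and Verstraëte [10] proved it in general.

In the other direction, Allen, Keevash, Sudakov and Verstraëte [2] showed that the statement is false when $C_4$ is replaced by $K_{2,3}$. This led them to conjecture that $\liminf \operatorname{ex}(n,\{C_3,C_4\})/z(n)>1$.

For the problem itself, only lower-order terms had been improved. Parsons [14] obtained $z(n)+\Omega(n)$ for infinitely many $n$ in 1976. The best previous bound, due to Ma and Yang [13], is

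$$\operatorname{ex}(n,\{C_3,C_4\})\ge z(n)+\Omega(n^{5/4}).$$

The balanced tripartite graphs of Lv, Lu and Fang [12] have about $0.3503\,n^{3/2}$ edges, just short of the bipartite constant $2^{-3/2}=0.3535\ldots$.

Analogous problems have been studied for triple systems. A *Berge four-cycle* consists of distinct vertices $v_1,\dots,v_4$ and distinct hyperedges $e_1,\dots,e_4$ with $v_i,v_{i+1}\in e_i$, where indices are taken modulo 4. Let $\operatorname{ex}_3(n,\mathrm{BC}_4)$ be the maximum number of hyperedges in an $n$-vertex 3-uniform hypergraph with no Berge four-cycle.

Lazebnik and Verstraëte [11] found the asymptotic maximum for triple systems of girth five. Ergemlidze, Győri and Methuku [6] extended this to linear triple systems with no Berge four-cycle. Without the linearity assumption, the best bounds were

$$(1+o(1))\Big(\frac n3\Big)^{3/2}\le \operatorname{ex}_3(n,\mathrm{BC}_4)\le \frac{n^{3/2}}{2+\sqrt2}+O(n).$$

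The lower bound comes from a construction of Bollobás and Győri [3]; see also [8]. The upper bound is due to Salia and Tompkins [15], improving [7].

### 1.2 New results

Our main theorem disproves Erdős's conjecture.

**Theorem 1.** *For every $q=16^j$ with $j\ge1$, there is a $\{C_3,C_4\}$-free graph with*

$$\frac74q^2-1\ \text{ vertices}\qquad\text{and}\qquad \frac{317}{384}q^3-\frac q3\ \text{ edges}.$$

*Consequently*

$$\limsup_{n\to\infty}\frac{\operatorname{ex}(n,\{C_3,C_4\})}{z(n)}\ \ge\ \sqrt{\frac{100489}{98784}}\ >\ 1.0085.$$

*Moreover, $\operatorname{ex}(n,\{C_3,C_4\})\ge1.002\,z(n)$ on a set of integers $n$ of positive lower density.*

Theorem 1 uses fields of characteristic two. Every odd characteristic also gives counterexamples, and these are 3-colourable.

**Theorem 2.** *For every odd prime $p$ there are $\varepsilon>0$ and a power $f$ of $p$ with the following property. For every sufficiently large power $q$ of $f$, there is a 3-colourable $\{C_3,C_4\}$-free graph with $n$ vertices, where $q^2\le n\le2q^2$, and at least $(1+\varepsilon)(n/2)^{3/2}$ edges.*

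Finally, the Bollobás–Győri construction is not asymptotically optimal for Berge four-cycles.

**Theorem 3.** *We have*

$$\limsup_{n\to\infty}\frac{\operatorname{ex}_3(n,\mathrm{BC}_4)}{(n/3)^{3/2}}>1.02
\qquad\text{and}\qquad
\liminf_{n\to\infty}\frac{\operatorname{ex}_3(n,\mathrm{BC}_4)}{(n/3)^{3/2}}>1.00005.$$

### 1.3 The idea

Start with the incidence graph of a plane. It has about $q^2$ vertices on each side and about $q^3$ edges. Delete $\delta q^2$ vertices from one side, where $\delta$ is small. This loses $\delta q^3$ edges, but it also lowers the target $(n/2)^{3/2}$ by about $\frac34\delta q^3$. We therefore need to add a little more than $\frac14\delta q^3$ edges.

In characteristic two, we delete an additive subgroup. We divide the other side into about $1/\delta$ classes, each essentially a scalar multiple of that subgroup. In each class we place a piece of a polarity graph of degree about $\delta q$. Any short cycle that mixes old and new edges would have to pass through a deleted vertex. The key point is that *the same deleted set works for all the classes*.

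This adds about $\frac12\delta q^3$ edges. The triangles inside the classes are edge-disjoint, so about $\frac13\delta q^3$ of the new edges survive their removal. Since $\frac13>\frac14$, there is a net gain.

Adding edges within a side of an incidence graph is an established idea. It appears in [13] and in constructions of small regular graphs of girth five [1, 9], where it yields lower-order gains. In Theorem 3 we also use the vertex doubling of [3] and the idea from [11] of taking the triangles of a $C_4$-free graph as hyperedges.

## 2. The general construction

Call a pair $(G,B)$ *admissible* if $G$ is a $C_4$-free graph, $B$ is an independent set of $G$, and no triangle of $G$ meets $B$.

Let $q$ be a prime power and let $W=\mathbb F_q^2$. For $x,y\in W$ write

$$[x,y]=x_1y_2-x_2y_1.$$

Put $A=W\setminus\{0\}$. The construction depends on a set $U\subseteq W$ and a function $\mu:A\to\mathbb F_q$. Write $\varphi(x)=\mu(x)x$, and let $B$ be a copy of $W\setminus U$ that is disjoint from $A$.

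Define a graph $G=G(U,\mu)$ on $A\cup B$ with two kinds of edges.

* Join $x\in A$ to $b\in B$ if $[x,b]=1$.
* Join $x,y\in A$ if

$$\mu(x)+\mu(y)=0,\qquad \mu(y)[x,y]=1,\qquad \varphi(x),\ \varphi(y),\ \varphi(x)+\varphi(y)\in U. \tag{1}$$

The first equation in (1) gives $\mu(x)[y,x]=\mu(y)[x,y]$, so (1) is symmetric in $x$ and $y$. There are no loops because $[x,x]=0$.

Let $\Gamma=G[A]$. Every edge $xy$ of $\Gamma$ satisfies

$$\mu(x)=-\mu(y)\ne0\qquad\text{and}\qquad [x,\varphi(y)]=[y,\varphi(x)]=1. \tag{2}$$

**Lemma 4.** *For every choice of $U$ and $\mu$, the pair $(G,B)$ is admissible.*

*Proof.* The set $B$ is independent by definition.

Call $w\in W$ a *witness* for distinct $x,y\in A$ if $[x,w]=[y,w]=1$. A pair has at most one witness. Indeed, if $x,y$ are linearly independent, these two linear equations have a unique solution. Otherwise $y=cx$ with $c\ne1$, and they have no solution.

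*Triangles.* A triangle meeting $B$ consists of a vertex $b\in B$ and an edge $xy$ of $\Gamma$. Then $b\notin U$ is a witness for $x,y$. On the other hand, (2) and the identities $[x,\varphi(x)]=[y,\varphi(y)]=0$ show that $\varphi(x)+\varphi(y)$ is a witness for $x,y$. This vector lies in $U$ by (1), which contradicts uniqueness.

*Four-cycles.* For a vertex $v$, put $\hat v=v$ if $v\in B$ and $\hat v=\varphi(v)$ if $v\in A$. For each $x\in A$, the map $v\mapsto\hat v$ is injective on the neighbourhood of $x$. To see this, note that neighbours in $B$ are sent injectively into $W\setminus U$. Neighbours in $A$, if there are any, are sent into $U$ by multiplication by the nonzero scalar $-\mu(x)$.

If $v$ is a common neighbour of distinct $x,y\in A$, then $\hat v$ is a witness for $x,y$. Hence any two vertices of $A$ have at most one common neighbour. Since $B$ is independent, every four-cycle would have two opposite vertices in $A$. Thus $G$ has no four-cycle. ∎

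We will use two simple counts.

**(C1)** Every nonzero $b\in B$ has exactly $q$ neighbours.

**(C2)** If $\lambda\ne0$ and $(x_1,y_1)\ne(0,0)$ are given, then exactly $q$ pairs $(x_2,y_2)$ satisfy $\lambda[x,y]=1$. In every such solution, $x$ and $y$ are distinct and nonzero. If $x_1=y_1=0$, there is no solution.

## 3. Characteristic two: proof of Theorem 1

Let $q=16^j$ and $m=q/16$. Fix a surjective $\mathbb F_{16}$-linear map $\tau:\mathbb F_q\to\mathbb F_{16}$. Each fibre of $\tau$ has $m$ elements. Let

$$U=\{w\in W:\tau(w_1)\in\mathbb F_4\}.$$

This is an additive subgroup of $W$ of index four.

Choose $\zeta\in\mathbb F_{16}^*$ of order five. The five sets $\zeta^{-i}\mathbb F_4^*$, for $0\le i\le4$, partition $\mathbb F_{16}^*$. Put

$$S_0=\mathbb F_4,\qquad S_1=S_2=S_3=S_4=\mathbb F_4^*.$$

Then the five classes

$$A_i=\{x\in A:\zeta^i\tau(x_1)\in S_i\}\qquad(0\le i\le4)$$

partition $A$. For $x\in A_i$, set $\mu(x)=\zeta^i$ and call $\zeta^i\tau(x_1)$ the *label* of $x$.

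Let $G=G(U,\mu)$. Since $0\in U$, (C1) gives

$$|A|=q^2-1,\qquad |B|=\tfrac34q^2,\qquad e(A,B)=\tfrac34q^3. \tag{3}$$

**Edges inside $A$.** By the linearity of $\tau$, we have $\varphi(x)\in U$ for every $x\in A$. As $U$ is closed under addition, the last condition in (1) always holds. In characteristic two, the first condition says that $\mu(x)=\mu(y)$. Therefore

$$xy\in E(\Gamma)\iff x,y\in A_i\ \text{ and }\ \zeta^i[x,y]=1\ \text{ for some }i.$$

Fix $i$ and $(a,b)\in S_i^2$. By (C2), the number of ordered adjacent pairs $(x,y)$ in $A_i$ with labels $(a,b)$ is $qm^2$, with one exception. When $i=0$ and $a=b=0$, the number is $q(m^2-1)$.

There are $16+4\cdot9=52$ choices of $(i,a,b)$. Hence

$$e(\Gamma)=\frac{q(52m^2-1)}2. \tag{4}$$

**Triangles.** By Lemma 4, every triangle of $G$ lies in $\Gamma$, and hence in a single class $A_i$.

Let $xy$ be an edge in $A_i$ with labels $a,b$. The vectors $x,y$ are linearly independent, and the equations $\zeta^i[x,z]=\zeta^i[y,z]=1$ have the unique solution $z=x+y$. This vector is nonzero, and it lies in $A_i$ exactly when $a+b\in S_i$. So $xy$ lies in one triangle if $a+b\in S_i$, and in no triangle otherwise.

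For $i=0$, all 16 label pairs satisfy $a+b\in S_i$. For each $i\ge1$, exactly the six pairs with $a\ne b$ do. This gives $16+4\cdot6=40$ choices of $(i,a,b)$, including the exceptional one. Each triangle contains six ordered adjacent pairs, so the number of triangles is

$$t(G)=\frac{q(40m^2-1)}6. \tag{5}$$

**Removing the triangles.** The triangles are edge-disjoint. Delete one edge from each. By Lemma 4, the resulting graph is $\{C_3,C_4\}$-free. By (3)–(5), it has $n_q=\frac74q^2-1$ vertices, and its number of edges is

$$
e_q=\frac34q^3+\frac{q(52m^2-1)}2-\frac{q(40m^2-1)}6
=\frac34q^3+\frac{q(58m^2-1)}3
=\frac{317}{384}q^3-\frac q3.
$$

Thus

$$\lim_{j\to\infty}\frac{e_q^2}{(n_q/2)^3}=\Big(\frac{317}{384}\Big)^2\Big(\frac87\Big)^3=\frac{100489}{98784}>1.0085^2.$$

Since $z(n)=(1+o(1))(n/2)^{3/2}$, this proves the bound on the limit superior.

Finally, $1.002\cdot1.004^{3/2}<1.0085$. Adding isolated vertices therefore gives $\operatorname{ex}(n,\{C_3,C_4\})\ge1.002\,z(n)$ whenever $q$ is large and $n_q\le n\le1.004\,n_q$. Since $n_{16q}/n_q\to256$, the union of these intervals has positive lower density. ∎

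**Example.** For $q=256$, the graph has $n=114\,687$ vertices and $13\,849\,856$ edges. The bound $z(n)\le\frac n4(1+\sqrt{2n-3})$ from [10] gives $z(n)<13\,762\,440$.

## 4. Odd characteristic: proof of Theorem 2

Let $p$ be an odd prime and let $K=\mathbb F_{p^2}$. Identify the additive group of $K$ with $\mathbb F_p^2$. Let $S$ be the set of nonzero vectors whose first nonzero coordinate lies in $\{1,\dots,(p-1)/2\}$. Then $S$ and $-S$ partition $K^*$, and

$$k:=|S|=\frac{p^2-1}2\ge4.$$

Put $c=(0,-1)$ and $D=K\setminus\{0,c\}$. Then $S\subseteq D$ and $|D|=2k-1$.

No two elements of $S$ sum to zero. If $a,b\in S$ satisfy $a+b=c$, then their first coordinates must both vanish, and so $a=b=(0,(p-1)/2)$. Consequently

$$\big|\{(a,b)\in S^2:a+b\in D\}\big|=k^2-1. \tag{6}$$

Let $F$ be a finite extension of $K$ whose order $f$ will be chosen below, and let $q$ be a power of $f$. Fix a surjective $F$-linear map $\tau:\mathbb F_q\to F$. Put

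$$U=\{w\in W:\tau(w_1)\in D\},\qquad \delta=\frac{|U|}{q^2}=\frac{2k-1}f.$$

Choose representatives $\lambda_1,\dots,\lambda_r$ for the cosets of $K^*$ in $F^*$, where $r=(f-1)/(2k)$. If $\tau(x_1)\ne0$, let $\mu(x)$ be the unique element of $\{\pm\lambda_1,\dots,\pm\lambda_r\}$ such that $\mu(x)\tau(x_1)\in S$. If $\tau(x_1)=0$, let $\mu(x)=0$.

Let $G=G(U,\mu)$. By (2), the function $\mu$ is nonzero and changes sign along every edge of $\Gamma$. Since $p$ is odd, $\Gamma$ is bipartite. Thus $G$ is 3-colourable, and by Lemma 4 it is $\{C_3,C_4\}$-free.

Each edge of $\Gamma$ can be written uniquely as $xy$ with $\mu(x)=-\lambda_i$ and $\mu(y)=\lambda_i$ for some $i$. We count these edges as follows.

1. There are $r$ choices of $i$.
2. Put $a=-\lambda_i\tau(x_1)$ and $b=\lambda_i\tau(y_1)$. These lie in $S$, and the last condition in (1) is equivalent to $a+b\in D$. By (6), there are $k^2-1$ choices of $(a,b)$.
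3. Given $i,a,b$, there are $(q/f)^2$ choices of $(x_1,y_1)$.
4. By (C2), there are then $q$ choices of $(x_2,y_2)$.

The zero vector belongs to $B$ and is isolated. Together with (C1), this gives

$$n=|V(G)|=(2-\delta)q^2-1,\qquad
e(G)=\Big(1-\delta+\frac{(f-1)(k^2-1)}{2kf^2}\Big)q^3-q.$$

As $q\to\infty$ with $f$ fixed, the ratio $e(G)/(n/2)^{3/2}$ tends to

$$R_f=\Big(1-\delta+\frac{(f-1)(k^2-1)}{2kf^2}\Big)\Big(1-\frac\delta2\Big)^{-3/2}.$$

For fixed $p$ and $f\to\infty$, we have

$$R_f=1+\frac1f\Big(\frac{k^2-1}{2k}-\frac{2k-1}4\Big)+O_p(f^{-2})
=1+\frac{k-2}{4kf}+O_p(f^{-2}).$$

Since $k\ge4$, we can fix $f$ with $R_f>1$. Any $\varepsilon$ with $0<\varepsilon<R_f-1$ then has the required property. ∎

## 5. Berge four-cycles: proof of Theorem 3

**Lemma 5.** *Let $(G,B)$ be any admissible pair. Put $A=V(G)\setminus B$, and let $t(G)$ be the number of triangles of $G$. Then*

$$\operatorname{ex}_3\big(|A|+2|B|,\mathrm{BC}_4\big)\ge e(A,B)+t(G).$$

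*Proof.* Add a new vertex $b'$ for each $b\in B$. Take as hyperedges all triangles of $G$, together with all triples $\{a,b,b'\}$ such that $a\in A$, $b\in B$ and $ab\in E(G)$.

Suppose that $v_1,e_1,\dots,v_4,e_4$ is a Berge four-cycle. Let $\pi$ send each $b'$ to $b$ and fix the vertices of $G$. Two vertices in a common hyperedge have equal or adjacent images under $\pi$. Since $G$ is $C_4$-free, the four images $\pi(v_i)$ cannot be distinct. So $b$ and $b'$ both occur among the $v_i$ for some $b\in B$.

If they are opposite, say $v_1=b$ and $v_3=b'$, then $e_1=e_2=\{v_2,b,b'\}$. This contradicts the distinctness of the hyperedges.

If they are consecutive, say $v_1=b$ and $v_2=b'$, then $v_3$ and $v_4$ are neighbours of $b$ in $A$. They are adjacent to each other because both lie in $e_3$. This gives a triangle meeting $B$, which contradicts admissibility. ∎

### 5.1 The limit superior

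Apply Lemma 5 to the graph $G$ of Section 3, before its triangles are removed. By (3) and (5), the resulting hypergraph has $\frac52q^2-1$ vertices, and its number of hyperedges is

$$\frac34q^3+\frac{q(40m^2-1)}6=\frac{149}{192}q^3-\frac q6.$$

The first assertion of Theorem 3 follows from

$$\Big(\frac{149}{192}\Big)^2\Big(\frac65\Big)^3=\frac{66603}{64000}>1.02^2.$$

### 5.2 The limit inferior

To cover all large $n$, we construct an admissible pair over a prime field.

Let $p\equiv1\pmod{324}$ be prime, and let $H$ be the subgroup of index 54 in $\mathbb F_p^*$. Its order is divisible by six, so it contains $-1$ and a primitive cube root of unity $\omega$.

Let $T$ be a set of coset representatives for $\{\pm1,\pm\omega,\pm\omega^2\}$ in $H$. Put $T_i=\omega^iT$ for $i\in\mathbb Z_3$. The six sets $\pm T_i$ partition $H$. For $s\in H$, write

$$h(s)=(s,s^{-1})\in\mathbb F_p^2.$$

Let $A=\mathbb F_p^2$, and let $B$ be the set of affine lines whose slope is not in $H$, including the vertical lines. Fix a colouring $\kappa:A\to\mathbb Z_3$, to be chosen below. Define $G$ on $A\cup B$ as follows.

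* Join each line in $B$ to its $p$ points.
* Join $x,y\in A$ if, for some $i$, we have $\kappa(x)=i$, $\kappa(y)=i+1$ and $y-x\in h(T_i)$.

Since $h(-s)=-h(s)$, every ordered pair $(x,y)$ of adjacent points satisfies $y-x=h(s)$ for a unique $s\in H$. This parameter determines the colours $(\kappa(x),\kappa(y))$. They are $(i,i+1)$ if $s\in T_i$, and $(i+1,i)$ if $s\in-T_i$.

**Claim.** *The pair $(G,B)$ is admissible for every colouring $\kappa$.*

*Proof.* The set $B$ is independent. Adjacent points determine a line of slope $s^{-2}\in H$, so no triangle meets $B$.

Two distinct neighbours $x+h(s)$ and $x+h(s')$ of a point $x$ determine a line of slope $-1/(ss')\in H$. Hence no four-cycle has exactly one vertex in $B$. No four-cycle has two vertices in $B$, because two distinct lines share at most one point.

It remains to exclude a four-cycle $xyzw$ in $A$. Write

$$y-x=h(a),\quad z-y=h(b),\quad w-x=h(a'),\quad z-w=h(b').$$

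Then $h(a)+h(b)=h(a')+h(b')=z-x\ne0$. In particular, $a+b=a'+b'\ne0$. Comparing second coordinates now gives $ab=a'b'$. Therefore $\{a,b\}=\{a',b'\}$ as multisets.

Since $y\ne w$, we have $a\ne a'$, and so $a=b'$. The ordered pairs $(x,y)$ and $(w,z)$ thus have the same parameter, which forces $\kappa(x)=\kappa(w)$. This is impossible because $x$ and $w$ are adjacent. ∎

Now choose $\kappa$ uniformly at random. For $x\in A$ and $t\in T$, consider the points

$$x,\qquad x+h(t),\qquad x+h(t)+h(\omega t).$$

Since $h(t)+h(\omega t)+h(\omega^2t)=0$, these points are distinct, and they form a triangle whenever their colours are $0,1,2$ in this order. That event has probability $1/27$. Different pairs $(x,t)$ for which it occurs give different triangles. Hence some colouring satisfies

$$t(G)\ge\frac{p^2|T|}{27}=\frac{p^2(p-1)}{8748}.$$

We have $|B|=p(p+1-|H|)=(\frac{53}{54}+o(1))p^2$ and $e(A,B)=p|B|$. By Lemma 5, there is a hypergraph with no Berge four-cycle on

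$$N_p=\Big(\frac{80}{27}+o(1)\Big)p^2$$

vertices whose number of hyperedges is at least

$$\Big(\frac{53}{54}+\frac1{8748}+o(1)\Big)p^3=\Big(\frac{8587}{8748}+o(1)\Big)p^3.$$

By the prime number theorem in arithmetic progressions, the ratio of consecutive primes congruent to 1 modulo 324 tends to one. For every large $n$, we can therefore choose $p$ with $(1-o(1))n\le N_p\le n$ and add isolated vertices. The second assertion of Theorem 3 follows from

$$\Big(\frac{8587}{8748}\Big)^2\Big(\frac{81}{80}\Big)^3=\frac{73\,736\,569}{73\,728\,000}>1.00005^2.$$

This completes the proof of Theorem 3. ∎

## 6. What remains open

Together with [5, 10], Theorem 1 shows that for odd $k\ge3$,

$$\operatorname{ex}(n,\{C_4,C_k\})\sim z(n)\quad\text{if and only if}\quad k\ge5.$$

We have not proved the stronger conjecture of Allen, Keevash, Sudakov and Verstraëte [2], which asks for a constant-factor gain for *every* large $n$. The gain in Theorem 2 tends to zero as the characteristic grows. A construction over prime fields with a gain independent of the prime, like that of Section 5.2 for hypergraphs, would settle their conjecture.

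The asymptotics of $\operatorname{ex}(n,\{C_3,C_4\})$ also remain undetermined. The bounds now stand at

$$0.3565<\limsup_{n\to\infty}\frac{\operatorname{ex}(n,\{C_3,C_4\})}{n^{3/2}}\le\frac12.$$

## References

1. M. Abreu, G. Araujo-Pardo, C. Balbuena and D. Labbate, Families of small regular graphs of girth 5, *Discrete Math.* 312 (2012), 2832–2842.
2. P. Allen, P. Keevash, B. Sudakov and J. Verstraëte, Turán numbers of bipartite graphs plus an odd cycle, *J. Combin. Theory Ser. B* 106 (2014), 134–162.
3. B. Bollobás and E. Győri, Pentagons vs. triangles, *Discrete Math.* 308 (2008), 4332–4336.
4. P. Erdős, Some recent progress on extremal problems in graph theory, *Congr. Numer.* 14 (1975), 3–14.
5. P. Erdős and M. Simonovits, Compactness results in extremal graph theory, *Combinatorica* 2 (1982), 275–288.
6. B. Ergemlidze, E. Győri and A. Methuku, Asymptotics for Turán numbers of cycles in 3-uniform linear hypergraphs, *J. Combin. Theory Ser. A* 163 (2019), 163–181.
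7. B. Ergemlidze, E. Győri, A. Methuku, N. Salia and C. Tompkins, On 3-uniform hypergraphs avoiding a cycle of length four, *Electron. J. Combin.* 30 (2023).
8. D. Gerbner and C. Palmer, Extremal results for Berge hypergraphs, *SIAM J. Discrete Math.* 31 (2017), 2314–2327.
9. L. K. Jørgensen, Girth 5 graphs from relative difference sets, *Discrete Math.* 293 (2005), 177–184.
10. P. Keevash, B. Sudakov and J. Verstraëte, On a conjecture of Erdős and Simonovits: even cycles, *Combinatorica* 33 (2013), 699–732.
11. F. Lazebnik and J. Verstraëte, On hypergraphs of girth five, *Electron. J. Combin.* 10 (2003), R25.
12. Z. Lv, M. Lu and C. Fang, Density of balanced 3-partite graphs without 3-cycles or 4-cycles, *Electron. J. Combin.* 29(4) (2022), P4.44.
13. J. Ma and T. Yang, On extremal numbers of the triangle plus the four-cycle, arXiv:2112.13689.
14. T. D. Parsons, Graphs from projective planes, *Aequationes Math.* 14 (1976), 167–189.
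15. N. Salia and C. Tompkins, A note on the extremal number of Berge-$C_4$, arXiv:2606.07126 (2026).
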